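\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[english]{babel}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pf}{\noindent\textit{Proof.} }
\newcommand{\eop}{\hfill$\blacksquare$\medskip}
\begin{document}
\title{A converse to the Poisson relation.\\
\large{\textit{Contributions of arbitrary closed trajectories and critical points}}.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every closed trajectory of a smooth Hamiltonian, and in particular every critical point, contributes to the microlocalized semi-classical trace formula at least as much as a non-degenerate orbit, up to a factor $h^{\varepsilon}$. Nothing is assumed about the flow. It follows that, for any principal symbol and a generic sub-principal symbol, the spectrum determines all the periods and all the critical values. We also prove that on every closed Riemannian manifold the Poisson relation for $\Delta+W$ is an equality when the potential $W$ is generic.
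\end{abstract}

\section{Introduction.}
Let $P_h$ be a self-adjoint $h$-pseudo-differential operator on $\R^n$ with principal symbol $p_0$. Suppose that its spectrum near $E$ consists of eigenvalues $\lambda_j(h)$, with orthonormal eigenfunctions $u_j$. Trace formulae describe, for small $h$, the sums
\begin{equation}\label{gamma}
\gamma(E,h,\varphi,\psi)=\sum_j\Theta(\lambda_j(h))\,\varphi\Big(\frac{\lambda_j(h)-E}{h}\Big)\langle\psi^w(x,hD_x)u_j,u_j\rangle .
\end{equation}
Here $\Theta$ is a cut-off equal to $1$ near $E$, $\hat\varphi$ has compact support, and $\psi$ selects a region of the phase space. For $\psi=1$ the sum depends only on the spectrum. Its classical counterpart is the set of closed trajectories of the Hamiltonian flow $\Phi_t$ of $p_0$:
\begin{equation*}
\mathcal{C}_E=\{(t,z)\in\R\times T^*\R^n:\ p_0(z)=E,\ \Phi_t(z)=z\}.
\end{equation*}
The Poisson relation says that $\gamma=\OO(h^\infty)$ if $\mathcal C_E$ does not meet $\supp\hat\varphi\times\supp\psi$. To read the dynamics from the spectrum one needs the opposite implication.

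This converse is usually obtained by computing a leading term. After the work of Gutzwiller \cite{GUT} and of Balian and Bloch \cite{BB}, this was done for non-degenerate or clean flows by Colin de Verdi\`ere \cite{CdV}, Chazarain \cite{Cha}, and Duistermaat and Guillemin \cite{DG}; see \cite{BU,CRR} for the semi-classical case. Non-degenerate critical levels were treated by Brummelhuis, Paul and Uribe \cite{BPU}, Khuat-Duy \cite{KhD} and Camus \cite{Cam1}, and certain degenerate orbits by Popov \cite{Pop}. Our starting point is the paper \cite{Cam2} of Camus, which computes the localized trace (\ref{gamma}) at a totally degenerate extremum with a definite leading form. Some further degenerate cases can be handled without an expansion; see Marvizi and Melrose \cite{MM}, Soga \cite{Sog}, and Li, Wu and Zhou \cite{LWZ}.

For a general smooth flow there are two possible obstructions. A degenerate trajectory might contribute nothing by itself, and different trajectories might cancel. Koval and Vig \cite{KV} produced cancellations of any finite order in convex billiards. For the Laplacian, equality in the Poisson relation is known for generic metrics \cite{DG} and for several special classes; we refer to Sutton \cite{Sut} for this long-standing problem.

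We show that the first obstruction never occurs, and that the second is removed by a generic lower order term. Such a term does not change the flow, so that our results concern every smooth Hamiltonian and every smooth metric. The closed trajectories may be non-isolated and degenerate to infinite order.

The main step is a lower bound, valid at every large frequency, for oscillatory integrals with an arbitrary smooth phase. For real-analytic phases Jeddi \cite{Jed}, following Malgrange \cite{Mal}, proved Palamodov's conjecture that a critical point prevents rapid decay for some amplitude; see also Barlet \cite{Bar}. We take two ideas from the analytic theory. One is to attach a non-zero vanishing cycle to the real domain of integration. The other is that Hodge symmetry limits the decay exponent to half the dimension, as it does for the complex oscillation index of an isolated singularity \cite{AGV}. Since a smooth phase has no Milnor fibre, we need estimates that are uniform over all polynomials of a given degree. We obtain them from a quantitative form of Griffiths' theory of residues \cite{Gri}.

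\section{Hypotheses and main results.}
Let $P_h=Op_h^w(p)$, where $p\sim\sum h^jp_j$ in the class $S(\mathfrak m)$ of a tempered weight $\mathfrak m\geq1$ (see \cite{Rob,Zw}). Let $J$ be a bounded open interval. We assume only the following.\medskip

$(H_1)$ \textit{The symbol $p$ is real and $|p_0+i|\geq c\,\mathfrak m$ for some $c>0$.}\medskip

$(H_2)$ \textit{The set $p_0^{-1}(\bar J)$ is compact.}\medskip

\noindent For small $h$ the spectrum is then discrete in any given compact subset of $J$, which contains $\OO(h^{-n})$ eigenvalues. In (\ref{gamma}) we take $E\in J$ and $\Theta\in C_0^\infty(J)$; another choice of $\Theta$ changes $\gamma$ by $\OO(h^\infty)$. Our convention is $\varphi(s)=\frac1{2\pi}\int e^{-its}\hat\varphi(t)dt$. Given bounded open sets $I\subset\R$ and $\Omega\subset T^*\R^n$, we put
\begin{equation*}
\|\gamma\|_M=\sup\{|\gamma(E,h,\varphi,\psi)|:\ \|\hat\varphi\|_{C^M}\leq 1,\ \|\psi\|_{C^M}\leq1\},
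\end{equation*}
where $\hat\varphi\in C_0^\infty(I)$ and $\psi\in C_0^\infty(\Omega)$.

\begin{theorem}\label{Main1}
Assume $(H_1)$ and $(H_2)$, and suppose that $\mathcal C_E\cap(I\times\Omega)$ contains a smooth sub-manifold of dimension $k\geq1$. Then for all $M$ and $\varepsilon>0$:
\begin{equation}\label{lower}
\|\gamma\|_M\geq h^{\frac{1-k}{2}+\varepsilon}\quad\text{for every sufficiently small }h.
\end{equation}
Moreover, there are fixed $\hat\varphi\in C_0^\infty(I)$ and $\psi\in C_0^\infty(\Omega)$ such that $\gamma(E,h,\varphi,\psi)$ is not $\OO(h^{\frac{1-k}2+\varepsilon})$ for any $\varepsilon>0$.
\end{theorem}

The exponent is optimal, since $\gamma=\OO(h^{\frac{1-k}2})$ when $\mathcal C_E$ is clean of dimension $k$. Every point $(T,z_0)\in\mathcal C_E$ lies on a curve contained in $\mathcal C_E$: this is $s\mapsto(T,\Phi_s(z_0))$ if $dp_0(z_0)\neq0$, and $\R\times\{z_0\}$ otherwise. The case $k=1$ therefore gives:

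\begin{corollary}\label{gap}
The following properties are equivalent.\newline
i) $\mathcal C_E$ does not meet $I\times\Omega$.\newline
ii) For all $\hat\varphi\in C_0^\infty(I)$ and $\psi\in C_0^\infty(\Omega)$, we have $\gamma=\OO(h^\infty)$.\newline
iii) For all such $\varphi$ and $\psi$, there is $\varepsilon>0$ with $\gamma=\OO(h^\varepsilon)$.
\end{corollary}

The next two results involve only eigenvalues. For a real symbol $q$, let $\gamma^q(E,h,\varphi)$ be the sum (\ref{gamma}) for the operator $P_h+hq^w$, with $\psi=1$.

\begin{definition}
A point $(T,E)\in(\R\setminus\{0\})\times J$ is silent for $q$ if it has a neighborhood $I\times J'$ such that, for all $E'\in J'$ and $\hat\varphi\in C_0^\infty(I)$, we have $\gamma^q(E',h,\varphi)=\OO(h^\varepsilon)$ for some $\varepsilon>0$.
\end{definition}

\begin{theorem}\label{Main2}
Assume $(H_1)$ and $(H_2)$. For $q$ in a residual subset of the Schwartz space $\mathcal S(T^*\R^n,\R)$:\newline
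a) $(T,E)$ is silent if and only if $\Phi_T$ has no fixed point of energy $E$;\newline
b) $E\in J$ is a critical value of $p_0$ if and only if no point $(T,E)$ is silent.\newline
If $p=\xi^2+V(x)$, then b) also holds for $q=W(x)$, with $W$ in a residual subset of $\mathcal S(\R^n,\R)$.
\end{theorem}

\begin{remark}
{\rm Some $q$ must be excluded. Let $n=1$, let $p=E\pm\frac12|z-z_\pm|^2$ near two points $z_\pm$, and suppose there is no other critical point of energy $E$. For $q=0$ these two points contribute $\sum_{j\in\Z}\varphi(j+\frac12+\frac{E-E'}h)$, which vanishes if $\supp\hat\varphi\subset\,]0,2\pi[$. Hence $(T,E)$ is silent for small $T>0$.}
\end{remark}

Finally, let $X$ be a closed Riemannian manifold of dimension $n\geq2$, with Laplacian $\Delta\geq0$. Let $\mathcal L$ be the set of lengths of its closed geodesics, iterates included. For $W\in C^\infty(X,\R)$ the wave trace is the distribution $w_W(t)=\Tr\cos(t\sqrt{\Delta+W})$.

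\begin{theorem}\label{Main3}
For every smooth metric on $X$, there is a residual set of potentials $W\in C^\infty(X,\R)$ for which
\begin{equation*}
\operatorname{sing\,supp}w_W=\{0\}\cup\mathcal L\cup(-\mathcal L).
\end{equation*}
In particular, the spectrum of $\Delta+W$ determines $\mathcal L$ for these potentials.
\end{theorem}

The inclusion $\subset$ and the singularity at $0$ are classical \cite{Cha,DG}. The theorem does not decide whether a prescribed potential, such as $W=0$, belongs to the residual set.

\section{Oscillatory representations.}
We first show that $\|\gamma\|_M$ controls an oscillatory integral with an arbitrary amplitude.

\begin{lemma}\label{rep}
a) Let $(T,z_0)\in\mathcal C_E\cap(I\times\Omega)$. Near this point there is a real smooth function $\Psi$, with critical set $\mathcal C_E$, such that for each $M$ there are $M'$ and $C$ with
\begin{equation}\label{rep1}
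\Big|\int e^{\frac ih\Psi}b\,dtdxd\xi\Big|\leq Ch^n(\|\gamma\|_M+h)\|b\|_{C^{M'}}
\end{equation}
for all $b$ supported in a fixed neighborhood of $(T,z_0)$.

b) Let $p_0=\xi^2+V(x)$, $V(x_0)=E$ and $dV(x_0)=0$. Define $\|\gamma\|'_M$ like $\|\gamma\|_M$, using only functions $\psi=a(x)$ supported near $x_0$. For $T\in I$ outside a discrete set there is a real phase $\tilde\Psi(t,x)$, critical along $\{x=x_0\}$, such that for $b$ supported near $(T,x_0)$:
\begin{equation}\label{rep2}
\Big|\int e^{\frac ih\tilde\Psi}b\,dtdx\Big|\leq Ch^{\frac n2}(\|\gamma\|'_M+h)\|b\|_{C^{M'}}.
\end{equation}
\end{lemma}
\pf a) Choose a Lagrangian plane transverse to $\{\xi=0\}$ and to its image by $d\Phi_T(z_0)$. After a metaplectic conjugation preserving $\{\xi=0\}$, this plane is $\{x=0\}$. Near $(T,z_0)$ the flow then has a generating function:
\begin{equation*}
\Phi_t(\partial_\xi S,\xi)=(x,\partial_xS),\qquad\partial_tS+p_0(x,\partial_xS)=0 .
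\end{equation*}
As in \cite{Cam2}, the critical set of $\Psi=S(t,x,\xi)-\langle x,\xi\rangle+tE$ is $\mathcal C_E$. For $\psi(t,z)$ supported near $(T,z_0)$ put
\begin{equation*}
\gamma[\psi]=\frac1{2\pi}\Tr\int e^{\frac ihtE}\psi^w(t,x,hD_x)e^{-\frac ihtP_h}\Theta(P_h)dt .
\end{equation*}
On products $\hat\varphi(t)\psi(z)$ this is (\ref{gamma}), so a Fourier decomposition in $t$ gives $|\gamma[\psi]|\leq C\|\gamma\|_M\|\psi\|_{C^{2M+2}}$. The propagator is an elliptic Fourier integral operator associated to the flow \cite{Rob,Zw}. With the proper additive constant in $S$, this yields
\begin{equation}\label{FIO}
\gamma[\psi]=h^{-n}\int e^{\frac ih\Psi}\sum_{j=0}^{n}h^jL_j\psi\,dtdxd\xi+\OO(h\|\psi\|_{C^{M''}}),
\end{equation}
where $L_j$ is a differential operator followed by the local diffeomorphism $(t,x,\xi)\mapsto(t,x,\partial_xS)$, and $L_0\psi=c_0\,\psi(t,x,\partial_xS)$ with a non-vanishing function $c_0$. We can thus solve $\sum h^jL_j\psi=b+\OO(h^{n+1})$ term by term, with bounds in finitely many derivatives of $b$. This gives (\ref{rep1}).

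b) Let $z_0=(x_0,0)$. The two upper blocks of $d\Phi_t(z_0)$ are analytic in $t$, and equal to $\mathrm{Id}+\OO(t)$ and $2t\,\mathrm{Id}+\OO(t^2)$. Both are invertible for $T$ outside a discrete set. Then $S$ exists without conjugation, and $\partial^2_\xi S$ is invertible. Let $\chi(\xi)$ be a cut-off equal to $1$ near $0$. If $\supp a$ is small, $a(x)(1-\chi(\xi))$ vanishes near $p_0^{-1}(E)$, so replacing $a$ by $a\chi$ changes the trace by $\OO(h^\infty)$. Stationary phase in $\xi$ turns (\ref{FIO}) into a formula of the same kind in the variables $(t,x)$, with the factor $h^{-n/2}$. Its phase is critical at the points $(t,x_0)$, because $\Psi$ is critical at $(t,z_0)$. We conclude as in a). \eop

The first variation of the wave trace with respect to a potential does not localize near one geodesic, so we shall use a variation of high order. Let $c$ be a closed geodesic of length $T$, not necessarily primitive. Let $\rho\in C_0^\infty(]0,T+1[)$ satisfy $\rho(T)\neq0$, with a support containing no other multiple of the primitive length of $c$. We put
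\begin{equation*}
Z(W,\tau)=\int\rho(t)e^{i\tau t}w_W(t)dt,\qquad\tau\geq1 .
\end{equation*}
With $H=\Delta+W$ and a large constant $A$ we have
\begin{equation}\label{Zbound}
Z=\Tr\Big((H+A)^{-n}\int(A-\partial_t^2)^n(\rho e^{i\tau t})\cos(t\sqrt H)dt\Big).
\end{equation}
The first factor is smooth in $W$ for the trace norm, and $\cos(t\sqrt H)$ is smooth in $W$ for the operator norm. Hence $Z$ is continuous in $W$, and all its derivatives in $W$ are $\OO(\tau^{2n})$, locally uniformly.

\begin{lemma}\label{wave}
There are $k\geq3$ and $x^0\in X^k$ such that, for any $W$, the kernel of the $k$-th differential $d^k_WZ$ is equal near $x^0$ to a finite sum
\begin{equation*}
\tau^{\frac{k(n-3)}2}\sum_{j}b_j(x,\tau)e^{i\tau f_j(x)}+r_\tau(x).
\end{equation*}
Here $\int r_\tau a=\OO(\tau^{-\infty})$ for each test function $a$, the $b_j$ are classical symbols in $\tau$, and the $f_j$ are real with $f_j(x^0)=T$ and $df_j(x^0)=0$. Moreover, $b_1$ is elliptic at $x^0$ and $d^2f_j(x^0)\neq d^2f_1(x^0)$ for $j\neq1$.
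\end{lemma}
\pf Fix $r_0>0$ smaller than the injectivity radius. Choose $0\leq s_1<\dots<s_k<T$ with all gaps, taken cyclically, smaller than $r_0$, and with more than $(T+1)/r_0+1$ of the $s_j$ in $[0,r_0]$. Let $x^0_j=c(s_j)$. By avoiding finitely many values for each $s_j$ in turn, we arrange that these points are distinct, and that no two are conjugate along an arc of $c$ of length at most $T$.

A closed geodesic of length less than $T+1$ is a union of at most $(T+1)/r_0+1$ arcs of length at most $r_0$. If it passes through all the $x_j^0$, one of these arcs contains two of the points chosen on $c([0,r_0])$. By uniqueness of short geodesics, it shares a segment with $c$. If its length is in $\supp\rho$, the geodesic is therefore $c$ or its reverse.

Let $\mathcal E(t)=\mathbf 1_{t>0}\sin(t\sqrt H)/\sqrt H$. For $t>0$, the derivative of $w_W$ in the direction $W_1$ is $-\frac t2\Tr(W_1\mathcal E(t))$, and that of $\mathcal E$ is the convolution $-\mathcal E*W_1\mathcal E$. So the kernel of $d^k_WZ$ is
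\begin{equation}\label{kernel}
\frac{(-1)^k}2\sum_\sigma\int t\rho(t)e^{i\tau t}\prod_{j=1}^k\mathcal E(t_j,x_j,x_{\sigma(j)})\,dt_1\dots dt_k,\qquad t=\sum t_j,
\end{equation}
where $\sigma$ runs over the $k$-cycles. By finite propagation speed the $t_j$ stay away from $0$. There $\mathcal E$ is a Lagrangian distribution associated to the geodesic flow \cite{DG}, and each covector in its wave front set has a non-zero $dt_j$ component.

Decompose each factor microlocally and integrate against $a(x)$. A product of pieces gives $\OO(\tau^{-\infty})$ unless its wave front set contains the covector $-\sum dt_j$. This requires geodesic arcs from $x_j$ to $x_{\sigma(j)}$ which join without a corner. For $x$ close to $x^0$, compactness and the preceding paragraph leave only the pieces near finitely many \emph{itineraries}. An itinerary is a cycle $\sigma$ together with arcs from $x_j^0$ to $x^0_{\sigma(j)}$ whose concatenation is $c$ or its reverse.

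The ends of such an arc are not conjugate, so nearby arcs have a smooth length $\ell_j(x,y)$. The corresponding piece of $\mathcal E$ is $\int_0^\infty e^{i\nu(\ell_j(x,y)-t)}e_j(x,y,\nu)d\nu$, with $e_j$ classical and elliptic of order $(n-3)/2$. The itinerary therefore contributes to (\ref{kernel}) a term of the stated form, with an elliptic amplitude and the phase
\begin{equation*}
f(x)=\sum_j\ell_j(x_j,x_{\sigma(j)}),\qquad f(x^0)=T,\quad df(x^0)=0 .
\end{equation*}
The itinerary made of the arcs $c([s_j,s_{j+1}])$ has the phase $f_1=\sum\mathrm{dist}(x_j,x_{j+1})$. Its reverse gives the same term, since $\mathcal E(t,x,y)=\mathcal E(t,y,x)$. Their sum defines $b_1$.

It remains to compare Hessians. We have $\partial_x\partial_y\ell_j\neq0$, because $-\partial_x\ell_j$ is the initial direction of the arc and $n\geq2$. So for $i\neq j$ the block $\partial_{x_i}\partial_{x_j}f$ is non-zero exactly when $i$ and $j$ are neighbors for $\sigma$. If $d^2f(x^0)=d^2f_1(x^0)$, then $\sigma$ is the natural cycle or its inverse. Since $f(x^0)=f_1(x^0)$, all the arcs are then minimizing, and the itinerary is one of the two above. \eop

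\section{Periods of real cycles.}\label{periods}
In this section $m\geq2$ and $D>m+2$ are even integers. Let $\mathcal P$ be the space of complex homogeneous polynomials (forms) of degree $D$ on $\C^m$. The discriminant $\Disc$ is a homogeneous polynomial on $\mathcal P$ which vanishes exactly at the forms having a critical point $x\neq0$. Let $\mathcal U=\{\Disc\neq0\}$. For $Q\in\mathcal U$ we consider the smooth hypersurfaces
\begin{equation*}
A_Q=\{Q=1\}\subset\C^m,\qquad Y_Q=\{F=0\}\subset\mathbb P^m,\quad F=Q(x)-x_0^D .
\end{equation*}
Since $Y_Q$ is transverse to $\{x_0=0\}$, the groups $H_{m-1}(A_Q,\Z)$ form a local system on $\mathcal U$. The periods of a class $\Gamma\in H_{m-1}(A_Q,\Z)$ are
\begin{equation*}
\pi_\alpha(\Gamma)=\int_\Gamma x^\alpha\sum_j(-1)^{j-1}x_j\,dx_1\wedge\dots\widehat{dx_j}\dots\wedge dx_m .
\end{equation*}
They are holomorphic in $Q$ along a flat family of classes. We write
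\begin{equation*}
\beta=\beta(\alpha)=\frac{m+|\alpha|}D,\qquad\mathcal A=\{\alpha\in\mathbb N^m:\ \beta<\tfrac m2,\ \beta\notin\Z\}.
\end{equation*}
Note that $\mathcal A$ contains all $\alpha$ with $|\alpha|\leq2$.

Let $\|\Gamma\|$ be the $L^2$ norm of the harmonic form on $Y_Q$ Poincar\'e dual to $\Gamma$, for the Fubini--Study metric. As $m-1$ is odd, all of $H^{m-1}(Y_Q)$ is primitive, and $\|\Gamma\|$ is the norm defined by the polarized Hodge structure. By a theorem of Griffiths and Schmid (\cite{GS}, \cite[\S3]{Sch}), a period map on the unit disc does not increase distances, from the hyperbolic metric to a suitably normalized invariant metric of the period domain. By homogeneity, the logarithm of the Hodge norm of a fixed non-zero vector is uniformly Lipschitz on that domain. Hence there is $C=C(m,D)$ such that
\begin{equation}\label{Schwarz}
\|\Gamma_{\zeta}\|\leq e^{C\,d_{\rm hyp}(\zeta,\zeta')}\|\Gamma_{\zeta'}\|
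\end{equation}
for every holomorphic map $\zeta\mapsto Q_\zeta$ of the disc into $\mathcal U$ and every flat family $\Gamma_\zeta$.

\begin{lemma}\label{Hodge}
For $Q\in\mathcal U$ in a bounded subset of $\mathcal P$ and $\Gamma\in H_{m-1}(A_Q,\Z)$ we have, with uniform constants:\newline
a) $\|\Gamma\|\leq C\max_{\alpha\in\mathcal A}|\pi_\alpha(\Gamma)|$;\newline
b) $|\pi_\alpha(\Gamma)|\leq C|\Disc Q|^{-C}\|\Gamma\|$ for $\alpha\in\mathcal A$;\newline
c) either $\|\Gamma\|=0$, or $\|\Gamma\|\geq c\,(1+|\log|\Disc Q||)^{-C}$.
\end{lemma}
The point of a) is that the constant stays bounded when $Y_Q$ degenerates.\medskip

\pf The tube over $\Gamma$ is $\mathcal T\Gamma=\{s^{1/D}x:\ x\in\Gamma,\ |s-1|=\frac12\}$. Integration in $s$ gives
\begin{equation}\label{tube}
\int_{\mathcal T\Gamma}\frac{x^\alpha dx}{(Q-1)^{q+1}}=\frac{2\pi i}D\binom{\beta-1}{q}\pi_\alpha(\Gamma).
\end{equation}
The form on the left has no pole along $\{x_0=0\}$ exactly when $\beta<q+1$.

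a) Let $\sum\eta^{p,q}$ be the harmonic form dual to $\Gamma$, which we may assume non-zero. It is real, so $\eta^{q,p}=\overline{\eta^{p,q}}$. We can therefore choose $(p,q)$ with $p+q=m-1$,
\begin{equation*}
q+1\leq\frac m2\quad\text{and}\quad\|\eta^{p,q}\|_{L^2}^2\geq\frac1m\|\Gamma\|^2 .
\end{equation*}
Put $\eta=\eta^{p,q}/\|\eta^{p,q}\|_{L^2}$. By the Hodge--Riemann relations, $|\int_\Gamma\eta|=\|\eta^{p,q}\|_{L^2}$.

The current $\Xi=\eta\wedge[Y_Q]$ on $\mathbb P^m$ is closed, of bidegree $(p+1,q+1)$, and $F\Xi=0$. The volume of $Y_Q$ depends only on $m$ and $D$, so the mass of $\Xi$ is bounded. Call a current \emph{bounded} if it is bounded in some fixed Sobolev space on $\mathbb P^m$, uniformly in $Q$ and $\Gamma$. Let $\mathcal G$ denote the Green operators of the Dolbeault Laplacians on the bundles $\OO(jD)$; they do not depend on $Q$.

Since $\mathbb P^m$ has no cohomology in odd degree, $u_0=\bar\partial^*\mathcal G\,\Xi$ satisfies $\bar\partial u_0=\Xi$. The K\"ahler identities give $\partial u_0=0$. Thus $du_0=\Xi$: off $Y_Q$ the form $u_0$ is smooth and closed, and
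\begin{equation*}
\int_{\mathcal T\Gamma}u_0=\pm\int_\Gamma\eta .
\end{equation*}
We now lower the antiholomorphic degree of $u_0$ by raising the order of its pole. On $\OO(jD)$-valued currents define
\begin{equation*}
\mathcal D_j=F^{j+1}\circ\partial\circ F^{-j}=F\partial-j\,\partial F\wedge,
\end{equation*}
the last expression being taken in a holomorphic trivialization. These differential operators have smooth coefficients, bounded uniformly in $Q$, and they satisfy $\mathcal D_{j+1}\mathcal D_j=0$ and $\bar\partial\mathcal D_j=-\mathcal D_j\bar\partial$. For $0\leq j\leq q$ we construct bounded currents $v_j$, of bidegree $(p+1+j,q-j)$, with values in $\OO((j+1)D)$ and smooth off $Y_Q$, such that
\begin{equation*}
\bar\partial v_j=0,\qquad\mathcal D_{j+1}v_j=0\qquad\text{on }\mathbb P^m .
\end{equation*}
We start with $v_0=Fu_0$. Bott's vanishing theorem states that $H^b(\mathbb P^m,\Omega^a(d))=0$ for $b>0$ and $d>0$. So for $j<q$ we have $v_j=\bar\partial y_j$, with $y_j=\bar\partial^*\mathcal Gv_j$. The current $v_{j+1}=-\mathcal D_{j+1}y_j$ has the required properties, and off $Y_Q$:
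\begin{equation*}
F^{-j-1}v_j-F^{-j-2}v_{j+1}=d(F^{-j-1}y_j).
\end{equation*}
Hence $u_0$ and $F^{-q-1}v_q$ have the same integral over $\mathcal T\Gamma$. But $v_q$ is a holomorphic section of $\Omega^m((q+1)D)$, and these sections form a fixed finite-dimensional space. Therefore
\begin{equation*}
F^{-q-1}v_q=\sum_{\beta(\alpha)<q+1}c_\alpha\frac{x^\alpha dx}{(Q-1)^{q+1}},\qquad|c_\alpha|\leq C .
\end{equation*}
Now apply (\ref{tube}). For the integer values of $\beta$ in this sum the binomial coefficient vanishes, and the other $\alpha$ belong to $\mathcal A$. This proves a).

b) Use (\ref{tube}) with $q+1=m/2$; the binomial coefficient is non-zero. By the {\L}ojasiewicz inequality, $|\nabla F|\geq\epsilon:=c|\Disc Q|^C$ on the unit sphere of $\C^{m+1}$. So $Y_Q$ has a tubular neighborhood of radius $c\epsilon$, on whose boundary $|F|\geq c'\epsilon^2$. Integrating the form of (\ref{tube}) along the normal circles gives a closed form on $Y_Q$ of size $\OO(\epsilon^{-m})$. Its integral over $\Gamma$ is $\OO(\epsilon^{-m}\|\Gamma\|)$.

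c) By Hironaka's theorem \cite{Hir} there is a proper modification of $\mathcal P$, bijective over $\mathcal U$, on which $\Disc$ is locally a monomial times a unit. Cover the preimage of our bounded set by finitely many polydiscs $\{|s_j|<\frac12\}$, each contained in such a chart $\{|s_j|\leq1\}$. A coordinate $s_j$ occurring in the monomial satisfies $|s_j|\geq c|\Disc Q|$. Its hyperbolic distance to $\frac12$ in the punctured disc is at most $C+\log|\log|s_j||$. Move the coordinates one after another to $\frac12$, and apply (\ref{Schwarz}) on the universal covers. We arrive at one of finitely many forms, where the non-zero norms of integer classes have a positive lower bound. \eop

We shall use the two forms
\begin{equation*}
Q^0=(x_1^2+\dots+x_m^2)^{D/2},\qquad Q^1=x_1^D+\dots+x_{m-1}^D .
\end{equation*}
Let $G$ be a real form, and let $Q=G+wQ^0\in\mathcal U$ with $\operatorname{Im}w>0$. The \emph{real cycle} of $A_Q$ is the image of $\mathbb S^{m-1}$ under $\theta\mapsto Q(\theta)^{-1/D}\theta$. Its periods are
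\begin{equation}\label{realperiod}
\int_{\mathbb S^{m-1}}\frac{\theta^\alpha d\theta}{(G(\theta)+w)^{\beta}}
=c_\beta\int_0^\infty\tau^{\beta-1}e^{i\tau w}\int_{\mathbb S^{m-1}}\theta^\alpha e^{i\tau G(\theta)}d\theta\,d\tau,\qquad c_\beta\neq0 .
\end{equation}
The next lemma is the only place where the existence of a critical point is used.

\begin{lemma}\label{variation}
Suppose that $G|_{\mathbb S^{m-1}}$ and its differential vanish at $e_m=(0,\dots,0,1)$, and that $G+wQ^0\in\mathcal U$ for $|w|=\varrho$. Let $\Gamma$ be the real cycle for $w=i\varrho$, and let $\Gamma'$ be its transport once around this circle. Then $\|\Gamma'-\Gamma\|\neq0$.
\end{lemma}
\pf Suppose that $\Gamma'-\Gamma$ is zero in $H_{m-1}(Y_Q,\R)$. By flatness this persists under small changes of $w$ and small real changes of $G$. Add to $G$ the form equal to $\epsilon(1-\theta_m^2)$ on the sphere, where $-\epsilon\neq0$ is a small regular value of $G/(1-\theta_m^2)$. Then $\pm e_m$ are non-degenerate, and they are the only critical points on the level $G=0$ of the sphere.

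Put $\kappa=2/D$ and
\begin{equation*}
U_j(w)=\int_{\mathbb S^{m-1}}(G+w)^{-\frac mD-j\kappa}d\theta,\qquad j=0,1,\quad\operatorname{Im}w>0 .
\end{equation*}
Since $\sum\theta_i^2=1$, these are sums of periods with $|\alpha|\leq2$. By Lemma \ref{Hodge} b), both continue to single-valued functions on an annulus around $|w|=\varrho$. Write the Laurent decomposition $U_1=U^++\sum_{j\geq1}c_jw^{-j}$. The function $U^+$ is holomorphic on the union of the upper half-plane and a disc of radius larger than $\varrho$. For $\operatorname{Im}v>0$ and $b>\kappa$ we have
\begin{equation*}
e^{\frac{i\pi\kappa}2}\int_0^\infty(v+is)^{-b}s^{\kappa-1}ds=B(\kappa,b-\kappa)v^{\kappa-b},
\end{equation*}
where $B$ is the beta function. Applied to $U_1$ near $w=i\varrho$, this gives
\begin{equation*}
B(\kappa,\tfrac mD)U_0(w)=e^{\frac{i\pi\kappa}2}\int_0^\infty U^+(w+is)s^{\kappa-1}ds+w^\kappa\sum_{j\geq1}c_jB(\kappa,j-\kappa)w^{-j}.
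\end{equation*}
The integral is holomorphic on the disc, $U_0$ is single-valued, and $\kappa\notin\Z$. So all the $c_j$ vanish, and $U_1$ extends holomorphically to $w=0$.

On the other hand, let $\chi$ be a cut-off with small support, equal to $1$ near $0$. Since $G$ is even, the points $\pm e_m$ contribute equally to the stationary phase formula, and
\begin{equation*}
\int_{\mathbb S^{m-1}}\chi(G)e^{i\tau G}d\theta=c\,\tau^{-\frac{m-1}2}(1+\OO(\tau^{-1})),\qquad c\neq0 .
\end{equation*}
The part of $U_1$ carried by $1-\chi(G)$ is holomorphic near $0$. The formula (\ref{realperiod}), with $\chi(G)$ inserted, then shows that $U_1^{(m)}(is)$ is unbounded as $s\to0^+$. This is a contradiction. \eop

\section{Lower bounds for degenerate oscillatory integrals.}
We write $z=(y,x)\in\R^k\times\R^l$, with $k+l\geq1$. A function is called \emph{critical along $x=0$} if it vanishes there together with its differential. We begin with a uniform bound for polynomials, which loses two powers of the frequency.

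\begin{lemma}\label{poly}
Fix $k,l,d,M,C_0$ and $0<\eta<1$. The following holds for all large $\lambda$. If $g(y,x)$ is a real polynomial of degree at most $d$, with coefficients bounded by $C_0$ and critical along $x=0$, then there are $\tau\in[\lambda^{1-\eta},\lambda^{1+\eta}]$ and $a\in C_0^\infty(]-3,3[^{k+l})$ such that
\begin{equation}\label{polybound}
\Big|\int e^{i\tau g}a\,dz\Big|>\lambda^{-\frac l2-2}\|a\|_{C^M}.
\end{equation}
\end{lemma}
\pf Suppose that (\ref{polybound}) fails for all $\tau$ and $a$. All constants below are independent of $g$ and $\lambda$.\medskip

\textit{Step 1: passage to a sphere.} Let $m\in\{l+1,l+2\}$ be even, and let $D>\max(2d,m+2)$ be even. For $\theta\in\mathbb S^{m-1}$ and $t=(y,u)\in\,]-1,1[^{k+l}$ put
\begin{equation*}
\Pi(\theta,t)=\big(y,\ \theta_m(\theta_1,\dots,\theta_l)+(1-\theta_m^2)u\big).
\end{equation*}
This is a submersion into $]-3,3[^{k+l}$: one uses the variables $(y,\theta)$ when $\theta=\pm e_m$, and $(y,u)$ elsewhere. The function $g\circ\Pi$ is an even polynomial in $\theta$. So it is the restriction of a form $G_t$ of degree $D$, which is a polynomial in $t$ with bounded coefficients. On the sphere, $G_t$ and its differential vanish at $e_m$. The image of $\theta^\alpha b(t)d\theta dt$ under $\Pi$ is a smooth density. Hence for $\alpha\in\mathcal A$:
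\begin{equation}\label{hyp}
\Big|\iint\theta^\alpha b(t)e^{i\tau G_t(\theta)}d\theta dt\Big|\leq C\lambda^{-\frac l2-2}\|b\|_{C^M},\qquad\lambda^{1-\eta}\leq\tau\leq\lambda^{1+\eta}.
\end{equation}

\textit{Step 2: a region free of singular forms.} We claim that $Q^1+wQ^0\in\mathcal U$ for small $w\neq0$. At a critical point with $\sum x_j^2=0$ we get $x_j=0$ for $j<m$, hence $x=0$. At a critical point with $\sum x_j^2=1$ we get $x_m=0$, and $x_j=0$ or $x_j^{D-2}=-w$ for $j<m$, which is impossible for small $w$. This proves the claim.

Let $e$ be the degree of $\Disc$. As a polynomial in $(s,w)$, $\Disc(G_0+sQ^1+wQ^0)$ has the fixed non-zero part $\Disc(sQ^1+wQ^0)$ in degree $e$. So we can fix $s\in[\lambda^{-m-2},2\lambda^{-m-2}]$ such that, with
\begin{equation*}
Q_{t,w}=G_t+sQ^1+wQ^0,\qquad\Disc Q_{t,w}=\sum_{j\leq e}d_j(t)w^j,
\end{equation*}
we have $\max_j\|d_j\|\geq c\lambda^{-(m+2)e}$, where $\|d_j\|$ is the largest modulus of a coefficient of $d_j$. The product of the non-zero $d_j/\|d_j\|$ ranges in a compact set of non-zero polynomials. So there are a real point $t_0\in[-\frac12,\frac12]^{k+l}$ and a constant $0<c_1<\frac12$ such that $|d_j(t)|\geq c_1\|d_j\|$ for all $j$ and all complex $t$ with $|t-t_0|<c_1$.

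Let $R$ be a large constant, to be chosen in Step 4. Two of the non-zero quantities $\|d_j\||w|^j$ are within a given factor of each other only for $\log|w|$ in an interval of bounded length. So there is $\varrho\in[\lambda^{-1},C_R\lambda^{-1}]$ such that, for $e^{-R}\varrho<|w|<e^R\varrho$, one term $d_j(t)w^j$ has at least twice the modulus of all the others together. For $\lambda$ large this gives
\begin{equation}\label{disc}
|\Disc Q_{t,w}|\geq\lambda^{-K},\qquad|t-t_0|<c_1,\quad w=i\varrho e^\zeta,\quad|\zeta|<R,
\end{equation}
with $K=(m+3)e+1$.

The real cycle at $(t_0,\zeta=0)$ extends to a flat family $\Gamma_{t,\zeta}$ on this simply connected domain. Let $\Pi_\alpha(t,w)$ be its periods, which are multivalued in $w$. For real $t$ and $\zeta$ they are given by (\ref{realperiod}), with $G=G_t+sQ^1$. In particular $\|\Gamma_{t_0,0}\|\leq C\lambda^{m/2}$, by Lemma \ref{Hodge} a). By (\ref{Schwarz}) the same bound holds on the domain of half the size. Lemma \ref{Hodge} b) and the Cauchy inequalities now give, for a fixed integer $L\geq m/\eta$ and large $\lambda$:
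\begin{equation}\label{apriori}
|\partial_w^L\Pi_\alpha|\leq\lambda^{K'},\qquad|t-t_0|\leq\frac{c_1}4,\quad|\zeta|\leq\frac R4 .
\end{equation}
The exponent $K'$ does not depend on $R$.\medskip

\textit{Step 3: a gain for real $\zeta$.} Here $\operatorname{Im}w=|w|$ is comparable to $\lambda^{-1}$. Dropping $sQ^1$ in (\ref{realperiod}) changes $\partial_w^L\Pi_\alpha$ by $\OO(s\lambda^{\beta+L+1})=\OO(\lambda^{L-1})$. After this, differentiate (\ref{realperiod}) $L$ times and integrate against $b(t)$. The range $\tau\leq\lambda^{1-\eta}$ contributes $\OO(\lambda^{(1-\eta)(\beta+L)})=\OO(\lambda^{L-1})$. The range $\tau\geq\lambda^{1+\eta}$ is exponentially small. In between we use (\ref{hyp}) and $\beta<\frac m2\leq\frac l2+1$. We obtain
\begin{equation*}
\Big|\int\partial_w^L\Pi_\alpha(t,w)b(t)dt\Big|\leq C_R\lambda^{L-1}\|b\|_{C^M}.
\end{equation*}
Take $b(t)=\epsilon^{-k-l}b_0((t-t_0)/\epsilon)$ with $\epsilon^{-(M+k+l)}=\lambda^{1/4}$, where $b_0\in C_0^\infty$ has integral $1$ and vanishing moments of orders $1$ to $N-1$. By (\ref{apriori}), the integral differs from the value at $t_0$ by $\OO(\epsilon^N\lambda^{K'})$, which is bounded for $N$ large. Thus
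\begin{equation}\label{real}
|\partial_w^L\Pi_\alpha(t_0,w)|\leq C_R\lambda^{L-\frac34},\qquad\zeta\in[-\tfrac R4,\tfrac R4].
\end{equation}

\textit{Step 4: continuation around the circle.} In the upper half of the disc $|\zeta|<R/4$, the harmonic measure of the semicircle is $\OO(1/R)$ at the points of $[0,2\pi i]$. Fix $R$ so that it is at most $1/(4K')$. By the two-constants theorem, (\ref{apriori}) and (\ref{real}) give $|\partial_w^L\Pi_\alpha(t_0,w)|\leq C\lambda^{L-1/2}$ for $\zeta\in[0,2\pi i]$. This segment corresponds to the circle $|w|=\varrho$. For $\Gamma=\Gamma_{t_0,0}$ and $\Gamma'=\Gamma_{t_0,2\pi i}$, Taylor's formula along the circle yields
\begin{equation*}
\pi_\alpha(\Gamma'-\Gamma)=\frac1{(L-1)!}\int_{|w|=\varrho}(i\varrho-w)^{L-1}\partial_w^L\Pi_\alpha(t_0,w)dw=\OO(\lambda^{-\frac12})
\end{equation*}
for all $\alpha\in\mathcal A$. By Lemma \ref{Hodge} a), $\|\Gamma'-\Gamma\|\leq C\lambda^{-1/2}$. But Lemma \ref{variation}, Lemma \ref{Hodge} c) and (\ref{disc}) give $\|\Gamma'-\Gamma\|\geq c(\log\lambda)^{-C}$. This is impossible for large $\lambda$. \eop

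To pass from some frequencies to all of them, we use an expansion which holds for any smooth phase on slowly shrinking neighborhoods.

\begin{lemma}\label{expansion}
Let $f$ be real and smooth near $0\in\R^d$, with $f(0)=0$. Let $a\in C_0^\infty(\R^d)$ and $\delta>0$. For every $N$, the integral $\int e^{i\tau f(z)}a(\tau^\delta z)dz$ is equal, modulo $\OO(\tau^{-N})$, to a finite linear combination of functions $\tau^{b}(\log\tau)^j$ with $b\in\R$ and $j\in\mathbb N$.
\end{lemma}
\pf We can replace $f$ by a Taylor polynomial of high degree, and assume that it is not zero. We use the classical method of resolution and Mellin transform (see \cite{AGV}). Resolve the singularities of $f(z)|z|^2$. Near a point above $0$ there are coordinates $u$ in which $f=\pm u^A$ with $A\neq0$, while $|z|^2$ and the Jacobian are monomials times units. Then $z=u^Bv(u)$, with $v$ analytic and non-vanishing. After a partition of unity and a division into orthants, our integral is a finite sum of terms
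\begin{equation*}
\int_{\R_+^d}e^{\pm i\tau u^A}\chi(\tau^\delta u^B,u)du,\qquad\chi\in C_0^\infty([0,\infty[^{d+1}).
\end{equation*}
For small positive $\operatorname{Re}\mu$ and $\operatorname{Re}\nu$ put
\begin{equation*}
\mathcal H(\mu,\nu)=\Gamma(\mu)e^{\pm\frac{i\pi\mu}2}\iint s^{\nu-1}u^{-\mu A-\nu B}\chi(s,u)dsdu,
\end{equation*}
where $\Gamma$ is now Euler's function. Integrations by parts continue $\mathcal H$ meromorphically to $\C^2$, with poles on a locally finite family of lines with real equations. The map $(\mu,\nu)\mapsto(\nu,\mu A+\nu B)$ is injective, and $\Gamma(\mu)e^{\pm i\pi\mu/2}$ grows at most polynomially in vertical strips. So, once its polar factors are removed, $\mathcal H$ decreases rapidly in $(\operatorname{Im}\mu,\operatorname{Im}\nu)$ for bounded real parts. By Mellin inversion our term equals
\begin{equation*}
(2\pi i)^{-2}\iint\tau^{-\mu-\delta\nu}\mathcal H(\mu,\nu)d\mu d\nu .
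\end{equation*}
(First replace $\pm i$ by a number with negative real part, then pass to the limit.) Move the real part of the contour until $\operatorname{Re}(\mu+\delta\nu)>N$, crossing the polar lines one at a time. Each crossing leaves integrals, along the polar line, of $\tau^{-\mu-\delta\nu}(\log\tau)^j$ times a rapidly decreasing meromorphic function with real poles. If $\mu+\delta\nu$ is constant on the line, these have the required form. Otherwise one more shift of contour finishes the proof. \eop

\begin{theorem}\label{osc}
Let $f(y,x)$ be real and smooth near $0\in\R^k\times\R^l$, and critical along $x=0$. For all $\delta>0$ and $\kappa>l/2$ there is $a\in C_0^\infty(\R^{k+l})$ such that, for every large $\tau$:
\begin{equation}\label{oscbound}
\Big|\int e^{i\tau f(\tau^{-\delta}z)}a(z)dz\Big|\geq\tau^{-\kappa}.
\end{equation}
\end{theorem}
\pf Suppose that for each $a$ the inequality fails along a sequence $\tau\to\infty$. By Lemma \ref{expansion} the integral is then $\OO(\tau^{-\kappa})$. By the Banach--Steinhaus theorem it is at most $C\tau^{-\kappa}\|a\|_{C^M}$, for some $M$ and all $a$ supported in $[-4,4]^{k+l}$.

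Let $r=\lambda^{-\delta(1+\eta)}$. For $\tau\in[\lambda^{1-\eta},\lambda^{1+\eta}]$ we have $1\leq\tau^{-\delta}/r\leq\lambda^{2\delta\eta}$. Fix $\kappa'\in\,]\frac l2,\kappa[$. If $\eta$ is small, a dilation of $a$ gives, for these $\tau$:
\begin{equation*}
\Big|\int e^{i\tau f(rz)}a(z)dz\Big|\leq C\lambda^{-\kappa'}\|a\|_{C^M}.
\end{equation*}
The same bound holds for the Taylor polynomial $g$ of $f(rz)$ of degree $d$, if $\delta d\geq\kappa'+2$. This polynomial has bounded coefficients and is critical along $x=0$.

We remove the loss in Lemma \ref{poly} by taking tensor powers. Choose $N$ with $N\kappa'>\frac{Nl}2+2$, and let $g_N=g(z_1)+\dots+g(z_N)$. An amplitude $a$ supported in $]-3,3[^{N(k+l)}$ is a superposition, by Fourier inversion, of products $\prod\chi(z_j)e^{i\langle z_j,\zeta_j\rangle}$ with a fixed cut-off $\chi$. Hence, for some $M'$:
\begin{equation*}
\Big|\int e^{i\tau g_N}a\Big|\leq C\lambda^{-N\kappa'}\|a\|_{C^{M'}},\qquad\lambda^{1-\eta}\leq\tau\leq\lambda^{1+\eta}.
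\end{equation*}
This contradicts Lemma \ref{poly} on $\R^{Nk}\times\R^{Nl}$. \eop

Given $M$ and $\varepsilon>0$, take $\kappa=\frac l2+\frac\varepsilon2$ and $\delta(M+k+l)<\frac\varepsilon2$. The amplitude $a_\tau(z)=a(\tau^\delta z)$ then satisfies, for every large $\tau$:
\begin{equation}\label{usable}
\Big|\int e^{i\tau f}a_\tau\,dz\Big|\geq\tau^{-\frac l2-\varepsilon}\|a_\tau\|_{C^M}>0 .
\end{equation}

We also need sums of several phases. Call a family of functions $u_\tau$ near $0\in\R^d$ \emph{negligible} if for each $N$ there is $M$ such that, for each $\delta>0$, we have $|\int u_\tau a|\leq C_{N,\delta}\tau^{-N}\|a\|_{C^M}$ for large $\tau$ and all $a$ supported in $\{|z|\leq\tau^{-\delta}\}$. By (\ref{usable}) with $k=0$, $e^{i\tau f}$ is not negligible when $df(0)=0$.

\begin{lemma}\label{sums}
Let $u_\tau=\sum_jb_j(z,\tau)e^{i\tau f_j(z)}$ be a finite sum, with classical symbols $b_j$ and real phases such that $f_j(0)=0$ and $df_j(0)=0$. Suppose that $b_1$ is elliptic at $0$, and that the Taylor series of $f_1$ differs from those of the other $f_j$. Then $u_\tau$ is not negligible.
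\end{lemma}
\pf Let $\mathcal K=\C[[z,\tau^{-1}]][\tau]$. Consider formal sums $\sum b_je^{i\tau f_j}$ with $b_j\in\mathcal K$, where $f_j$ now runs over the distinct Taylor series of our phases. Each has a smooth realization by Borel's lemma, and two realizations differ by $\OO(\tau^{-\infty})$ on $\{|z|\leq\tau^{-\delta}\}$. So negligibility is a property of the formal sum. The negligible sums form a $\mathcal K$-module which is stable under differentiation.

Suppose that this module is not zero. Take a non-zero element with the fewest terms, and let $be^{i\tau f}$ be one of its terms. The operators $\partial_\nu-i\tau\partial_\nu f$ act on this term by differentiating $b$. After multiplying by a power of $\tau$ and applying some of them, we can make $b$ a unit of $\C[[z,\tau^{-1}]]$. Dividing, we get $b=1$. One more application removes this term, and hence all terms, by minimality. So each other term satisfies
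\begin{equation*}
\partial_\nu b_j+i\tau\,\partial_\nu(f_j-f)\,b_j=0,\qquad\nu=1,\dots,d .
\end{equation*}
Since $f_j\neq f$, the highest power of $\tau$ shows that $b_j=0$. Thus $e^{i\tau f}$ is negligible, which is false. The module is therefore zero, whereas the formal sum of $u_\tau$ is not. \eop

\section{Proof of the main results.}
\noindent\textit{Proof of Theorem \ref{Main1}.} We may assume $\varepsilon<1$. Apply Lemma \ref{rep} a) at a point of the given sub-manifold. In coordinates which straighten this sub-manifold, $\Psi$ minus a constant is critical along $x=0$, with $l=2n+1-k$. We combine (\ref{rep1}) with (\ref{usable}), used for $\tau=1/h$, $M'$ and $\varepsilon/2$:
\begin{equation*}
h^{n+\frac{1-k}2+\frac\varepsilon2}\leq Ch^n(\|\gamma\|_M+h).
\end{equation*}
This proves (\ref{lower}).

Now restrict the supports of $\hat\varphi$ and $\psi$ to compact neighborhoods of the chosen point, so that the pairs $(\hat\varphi,\psi)$ form a Fr\'echet space. Consider the closed sets
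\begin{equation*}
\{(\hat\varphi,\psi):\ |\gamma|\leq jh^{\frac{1-k}2+\frac1j}\text{ for all }h\leq1/j\},
\end{equation*}
for large integers $j$. If one of them had an interior point, bilinearity would give $\|\gamma\|_M=\OO(h^{\frac{1-k}2+\frac1j})$ for some $M$ and smaller $I,\Omega$. This contradicts (\ref{lower}). By Baire's theorem some pair lies in none of these sets. \eop

In the same way, (\ref{rep2}) and (\ref{usable}) with $k=1$ and $l=n$ give, in the situation of Lemma \ref{rep} b):
\begin{equation}\label{lower2}
\|\gamma\|'_M\geq h^\varepsilon\quad\text{for every sufficiently small }h .
\end{equation}

\noindent\textit{Proof of Theorem \ref{Main2}.} The set $\mathcal F$ of points $(T,E)$ such that $\Phi_T$ has a fixed point of energy $E$ is closed in $(\R\setminus\{0\})\times J$. Its complement is silent for all $q$, by the Poisson relation. The set of silent points is open. So for a) it suffices to treat a countable dense subset of $\mathcal F$, and hence a single point $(T,E)\in\mathcal F$.

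Let $K$ be a compact interval with rational ends, containing $T$ in its interior but not containing $0$. For large integers $j$ put
\begin{equation*}
S_j=\{q:\ |\gamma^q(E,h,\varphi)|\leq jh^{\frac1j}\|\hat\varphi\|_{C^j}\ \text{ for all }h\leq1/j,\ \supp\hat\varphi\subset K\}.
\end{equation*}
Since $q^w$ is relatively compact, the spectrum stays discrete on $\supp\Theta$, and $\gamma^q$ is continuous in $q$ for fixed $h$. So $S_j$ is closed. If $(T,E)$ is silent for $q$, Baire's theorem in the variable $\hat\varphi$ shows that $q\in S_j$ for some $K$ and $j$. It remains to prove that $S_j$ has no interior point.

Let $q$ be an interior point. Take a real $\psi\in C_0^\infty$, and put $P_s=P_h+h(q+s\psi)^w$ and $g(s)=\gamma^{q+s\psi}(E,h,\varphi)$. Then $g(s)=\OO(h^{1/j})$ on a fixed interval around $0$. The functions $\phi_h(\sigma)=\Theta(E+h\sigma)\varphi(\sigma)$ are bounded in $\mathcal S(\R)$. If $\Theta_1\in C_0^\infty(J)$ equals $1$ on $\supp\Theta$, then
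\begin{equation*}
g'(s)=\Tr\Big(\psi^w\,\Theta_1(P_s)\,\phi_h'\big(\tfrac{P_s-E}h\big)\Big).
\end{equation*}
By Duhamel's formula, $\|\partial_s^Le^{-itP_s/h}\|\leq(|t|\,\|\psi^w\|)^L$. So all $s$-derivatives of the last factor are bounded, uniformly in $h$. By the functional calculus \cite{Rob}, all $s$-derivatives of $\Theta_1(P_s)$ have trace norm $\OO(h^{-n})$. Hence $g^{(L)}=\OO(h^{-n})$ for each $L$. The interpolation inequality
\begin{equation*}
|g'(0)|\leq C_L\big(\epsilon^{-1}\sup|g|+\epsilon^{L-1}\sup|g^{(L)}|\big),
\end{equation*}
with $\epsilon=h^{1/(2j)}$ and $L$ large, gives $g'(0)=\OO(h^{1/(2j)})$. Modulo $\OO(h^\infty)$, $g'(0)$ is the sum $\gamma(E,h,\varphi',\psi)$ for the operator $P_h+hq^w$. As $0\notin K$, the Fourier transform of $\varphi'$ is an arbitrary smooth function supported in $K$. This contradicts Corollary \ref{gap}, and a) is proved.

A critical point is fixed by every $\Phi_T$. On a compact regular energy surface, $\Phi_T$ has no fixed point for small $T\neq0$. So b) follows from a).

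For $p=\xi^2+V$ we repeat the argument with $q=W(x)$ and $\psi=a(x)$. We use a countable set of points $(T,E)$, dense among those with $E$ critical, at which Lemma \ref{rep} b) applies. An interior point of $S_j$ gives $\gamma(E,h,\varphi',a)=\OO(h^{1/(2j)})$ for all $\varphi$ and $a$. By the Banach--Steinhaus theorem, this contradicts (\ref{lower2}). \eop

\noindent\textit{Proof of Theorem \ref{Main3}.} The singular support of $w_W$ is closed and symmetric. We use countably many closed geodesics, whose lengths $T$ are dense in $\mathcal L$, and for each of them a sequence of cut-offs $\rho$ whose supports shrink to $T$. It then suffices to prove, for $c$ and $\rho$ as in Section 3, that the set of $W$ with $Z(W,\tau)=\OO(\tau^{-\infty})$ is meagre.

The sets
\begin{equation*}
S_{N,j}=\{W:\ |Z(W,\tau)|\leq j\tau^{-N}\text{ for all }\tau\geq1\}
\end{equation*}
are closed, so the union of their boundaries is meagre. Suppose that $W$ is outside this union and that $Z(W,\tau)=\OO(\tau^{-\infty})$. Then for each $N$ it is an interior point of some $S_{N,j}$.

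Take $k$ and $x^0$ from Lemma \ref{wave}, and let $W_1,\dots,W_k\in C^\infty(X,\R)$. The function $g(s)=Z(W+\sum s_iW_i,\tau)$ is $\OO(\tau^{-N})$ on a neighborhood of $0\in\R^k$ which depends on $N$ but not on $\tau$. By (\ref{Zbound}), its derivatives of order $k+1$ are $\OO(\tau^{2n})$. A finite difference with step $\tau^{-N/(k+1)}$ gives
\begin{equation*}
\partial_{s_1}\dots\partial_{s_k}g(0)=\OO(\tau^{2n-\frac N{k+1}}).
\end{equation*}
Since $N$ is arbitrary, $d^k_WZ(W_1,\dots,W_k)=\OO(\tau^{-\infty})$. By the Banach--Steinhaus theorem for multilinear forms and a Fourier decomposition of the test function, the kernel of $d_W^kZ$ is negligible at $x^0$. So is the remainder $r_\tau$ of Lemma \ref{wave}. Hence $\sum b_je^{i\tau(f_j-T)}$ is negligible. This contradicts Lemma \ref{sums}, because $b_1$ is elliptic and the Hessian of $f_1$ differs from all the others. \eop

\end{document}
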